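\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Compactness of Hecke operators for $\PGL_2$ on curves over local fields}
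\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke operators of the analytic Langlands correspondence for $\PGL_2$ are compact, on curves of any genus and over any local field of characteristic zero. The main tool is a metric of bounded volume on the fibres of the Hecke correspondence, obtained from a holomorphic $1$-form on a Prym variety. Over $\CC$ we also show that the operators have no common kernel. This proves the compactness conjecture of Etingof, Frenkel and Kazhdan for $\PGL_2$ over $\CC$, and shows that the joint spectrum is discrete with finite multiplicities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Spectral theory on moduli spaces of bundles is at the centre of the Langlands program. For a curve over a finite field, one diagonalizes Hecke operators acting on functions on a discrete set of bundles. For a curve over a local field the bundles form an analytic manifold, and the Hecke operators become integral operators. Early instances were studied by Braverman--Kazhdan \cite{BK06} and Kontsevich \cite{Kon}, and Teschner \cite{Tes} proposed a related spectral problem for the quantum Hitchin system. The general theory is the analytic Langlands correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}.

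This theory rests on an analytic hypothesis. The Hecke operators are first defined on a dense subspace of the Hilbert space of square integrable half-densities. The \emph{compactness conjecture} \cite[Conjecture 1.2]{EFK2} predicts that they extend to commuting compact normal operators with no common kernel; see also the survey \cite{BK22}. Even boundedness is not formal. The operators integrate over subvarieties of high codimension, and these subvarieties can run into the unstable locus.

For $\PGL_2$ and the projective line with marked points, the conjecture was proved in \cite{EFK3}, where an explicit formula writes a Hecke operator as an integral of unitary operators. Klyuev \cite{Kly} studied the case of genus one over $\CC$. To our knowledge, the conjecture was not known for any curve of genus at least two. In this paper we treat all curves.

Let $F$ be a local field of characteristic zero. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $F$, and let $S\subset X(F)$ be a finite set with
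\[
2g-2+\#S>0.
\]
Let $\cH$ be the Hilbert space of half-densities on the $F$-points of the moduli space of $\PGL_2$-bundles on $X$ with parabolic structure at $S$. For $x\in X(F)\setminus S$, let $H_x$ be the Hecke operator of Definition \ref{defH}. Our main result is the following.

\begin{thm}\label{main}
The integral defining $H_x\varphi$ converges absolutely almost everywhere for every $\varphi\in\cH$. The operators $H_x$, $x\in X(F)\setminus S$, are compact and self-adjoint on $\cH$, and they commute.
\end{thm}

The set $S$ may be empty when $g\ge2$. The Hecke operators attached to the other nonzero dominant coweights of $\PGL_2$ are powers of $H_x$ up to normalization, so they are compact as well. Over the complex numbers we also obtain the remaining assertion of the conjecture.

\begin{thm}\label{kernel}
Let $F=\CC$, and let $U\subset X\setminus S$ be a nonempty open set. Then $\bigcap_{x\in U}\ker H_x=0$. In particular, $\cH$ is the Hilbert direct sum of the joint eigenspaces of the operators $H_x$, and these eigenspaces are finite dimensional.
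\end{thm}

Thus the compactness conjecture holds in full for $\PGL_2$ over $\CC$. We do not prove the assertion on the common kernel for $F\ne\CC$, and we do not treat groups of higher rank or fields of positive characteristic.

Our approach to fibre integrals has a parallel in the work of Li, Wang and Xu on the CM line bundle \cite[Sections 3, 4.2 and 7]{LWX}. They need to control such integrals up to the boundary of a proper moduli space. They put a canonical metric with fixed fibre volume on the relative canonical bundle, and then cut out a thin neighbourhood of the singular locus whose mass is small uniformly in the fibre. Their metric is K\"ahler--Einstein, and the smallness comes from klt singularities. We take analogous steps for the two $\PP^1$-fibrations of the Hecke correspondence, with both inputs supplied by the Hitchin system \cite{Hit,BNR}.

First, we dominate the Hecke correspondence by a proper moduli space, namely a Prym variety. It carries a holomorphic $1$-form $\theta$, and the kernel of $H_x$ is exactly the geometric mean of the restrictions of $|\theta|$ to the two families of fibres. These fibres have bounded volume, so $H_x$ is bounded.
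Second, we estimate the mass near the boundary. It need not be uniformly small for either fibration. However, a translation invariant vector field with Zariski dense orbits is the sum of two vectors tangent to the two fibrations. This allows us to cut a neighbourhood of the boundary into pieces, each of which is uniformly small for one of them.
Third, the operator that remains is compact, because a power of it is a norm limit of Hilbert--Schmidt operators.
Finally, to prove Theorem \ref{kernel} we let two Hecke points collide, and recover the identity operator from Harish-Chandra's limit formula.

Section \ref{s-hecke} recalls the definition of $H_x$. In Section \ref{s-prym} we construct the Prym variety. Section \ref{s-metric} contains the estimates of fibre integrals, which depend on a lemma proved in Section \ref{s-app}. Theorems \ref{main} and \ref{kernel} are proved in Sections \ref{s-compact} and \ref{s-kernel}.

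\section{Half-densities and Hecke operators}\label{s-hecke}

We write $|\cdot|$ for the normalized absolute value of $F$, extended to $\overline F$. For $F=\CC$ it is the square of the usual modulus. In all cases $|a+b|\le4\max(|a|,|b|)$, and a ball $\{|u|\le r\}\subset F$ has volume at most $Cr$. A top degree form $\omega$ on an $F$-analytic manifold defines a density $|\omega|$, and sections of $|K|^{1/2}$ are called half-densities. Geometric statements are checked over $\overline F$, which we identify abstractly with $\CC$.

Let $\Bun$ be the stack of $\PGL_2$-bundles on $X$ with a Borel reduction at each point of $S$. A geometric point is a rank two bundle $E$, up to twist, with lines $\ell_s\subset E_s$ for $s\in S$. The stack is smooth and has two components, distinguished by the parity of $\deg E$. Its general points have no automorphisms, so we can fix a dense open substack $M\subset\Bun$ which is a smooth variety. We put
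\[
\cH=L^2\big(M(F),|K_M|^{1/2}\big).
\]
This space does not depend on $M$, since nowhere dense subvarieties have measure zero.

Fix $x\in X(F)\setminus S$ and a local coordinate $t$ at $x$, and put $D=S\cup\{x\}$. Let $\cZ$ be the stack defined in the same way with $D$ in place of $S$. Given a point of $\cZ$, let $E'\subset E$ be the subsheaf of sections whose value at $x$ lies in $\ell_x$. We call $E'$ an \emph{elementary modification} of $E$. There are two $\PP^1$-fibrations
\[
p_1,p_2:\cZ\to\Bun,
\]
which remember $E$ and $E'$ respectively, together with the lines at $S$. Let $T_1$ and $T_2$ be their relative tangent bundles. We denote by $Z\subset p_1^{-1}(M)\cap p_2^{-1}(M)$ a dense open subvariety, which we are free to shrink.

Let $\fg_1$ and $\fg_2$ be the sheaves of traceless endomorphisms of $E$ and $E'$ that preserve the lines at $S$, and put $\fp=\fg_1\cap\fg_2$. The tangent space of $Z$ is $H^1(X,\fp)$, and $T_i=\fg_i/\fp$ embeds in it by the connecting homomorphism. In a local frame of $E$ whose first vector spans $\ell_x$, the lines $T_1$ and $T_2$ are generated by
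\begin{equation}\label{v12}
v_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
v_2=\begin{pmatrix}0&t^{-1}\\0&0\end{pmatrix}.
\end{equation}
The formula $\la v,v'\ra=\Res_x\tr(vv')\,dt$ defines a perfect pairing $T_1\otimes T_2\to\cO_{\cZ}$, and $\la v_1,v_2\ra=1$.

Choose local generators $\kappa_i$ of $T_i^*$ such that $\kappa_1\otimes\kappa_2$ is this pairing. If $\varphi$ is a half-density on $M(F)$, then $p_i^*\varphi\,|\kappa_i|^{1/2}$ is locally a half-density on $Z(F)$.

\begin{defn}\label{defH}
For a Borel set $\Omega\subset Z(F)$, define $H_\Omega$ by
\begin{equation}\label{form}
(H_\Omega\varphi,\psi)=\int_\Omega\big(p_1^*\varphi\,|\kappa_1|^{1/2}\big)\big(p_2^*\overline\psi\,|\kappa_2|^{1/2}\big).
\end{equation}
The integrand does not depend on the choice of $\kappa_1,\kappa_2$. The \emph{Hecke operator} is $H_x=H_{Z(F)}$.
\end{defn}

We let $\|H_\Omega\|\in[0,\infty]$ be the supremum of \eqref{form} over nonnegative $\varphi,\psi$ of norm one. This quantity is monotone and subadditive in $\Omega$. If it is finite, then by Tonelli's theorem $H_\Omega$ is a bounded operator of that norm, given almost everywhere by an absolutely convergent integral over the fibres of $p_2$.

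\begin{rem}
The pairing gives an isomorphism $p_1^*K_{\Bun}\cong p_2^*K_{\Bun}\otimes T_2^{-2}$. The definition in \cite{EFK2} uses the Beilinson--Drinfeld isomorphism between the same line bundles. Regular functions on $\cZ$ are locally constant, because each component is connected by chains of complete rational curves (see the proof of Lemma \ref{chain}). So the two definitions agree up to a positive constant on each component.
\end{rem}

The involution of $\cZ$ that replaces $E'\subset E$ by $E(-x)\subset E'$ exchanges $p_1$ and $p_2$ and preserves the pairing. Hence $H_x$ is self-adjoint once it is bounded. For $y\ne x$, Fubini's theorem writes both $(H_xH_y\varphi,\psi)$ and $(H_yH_x\varphi,\psi)$ as the integral \eqref{form} over the space of bundles with lines at $x$ and $y$, with $\kappa_i$ replaced by $\kappa_i^x\wedge\kappa_i^y$. Hence the operators commute once they are bounded.

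\section{Consequence of the spectral correspondence}\label{s-prym}

By Serre duality, a cotangent vector to $Z$ is a traceless Higgs field $\Phi:E\to E\otimes K_X(D)$ whose residue at each $s\in D$ kills $\ell_s$ and has image in $\ell_s$. The Hitchin map sends $\Phi$ to
\[
-\det\Phi\in H^0(X,K_X^2(D)).
\]
This vector space has dimension $3g-3+\#D=\dim Z$. Call $q\in H^0(X,K_X^2(D))$ \emph{regular} if it has a pole at every point of $D$ and only simple zeros. For regular $q$, the equation $\lambda^2=q$ defines a smooth double cover $\rho:Y\to X$, branched at the zeros and poles of $q$, and $\lambda$ is a holomorphic $1$-form on $Y$. The Prym variety of $\rho$ is connected, and its dimension is $\dim Z$ by the Hurwitz formula.

The goal of this section is the following proposition.

\begin{prop}\label{prym}
Over a finite extension $F'$ of $F$, there exist a disjoint union $A$ of two geometrically simple abelian varieties, a morphism $\pi:A\to\cZ_{F'}$, a translation invariant $1$-form $\theta$ and a translation invariant vector field $\xi$ on $A$, with the following properties.
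\begin{enumerate}
\item After shrinking $Z$, the map $A^\circ:=\pi^{-1}(Z)\to Z_{F'}$ is finite, \'etale and surjective, and $A^\circ$ is dense in $A$.
\item On $A^\circ$ there are vector fields $\xi_i$, with $d\pi(\xi_i)\in T_i$, such that
\begin{equation}\label{key}
\xi=\xi_1+\xi_2,\qquad \theta(\xi_1)=\theta(\xi_2)=\la\xi_1,\xi_2\ra=1 .
\end{equation}
\end{enumerate}
\end{prop}

We need two lemmas. The first is the rank two case of the existence of very stable bundles \cite{Lau}. The second is an application of Picard--Lefschetz theory. We include the proofs.

\begin{lem}\label{verystable}
For very general $z$ in each component of $Z$, the Hitchin map $T_z^*Z\to H^0(X,K_X^2(D))$ is surjective.
\end{lem}

\begin{proof}
The map is homogeneous, and its source and target have the same dimension. So it suffices to show that $T_z^*Z$ contains no nonzero nilpotent $\Phi$. Suppose that $\Phi$ is one, with kernel $N\subset E$. Consider the scheme of points of $Z$ equipped with a line subbundle, with the same relative degree as $N$ and the same incidences with the lines $\ell_s$. Its tangent space at $(z,N)$ is $H^1(X,\fp\cap\mathfrak b)$, where $\mathfrak b$ consists of the endomorphisms preserving $N$. Since $\tr(\Phi\,\mathfrak b)=0$, the covector $\Phi$ annihilates the image of this space in $T_zZ$. Thus $z$ is a critical value of one of countably many morphisms of finite type. By generic smoothness, $z$ is not very general.
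\end{proof}

\begin{lem}\label{simple}
There is a regular $q$ whose Prym variety is simple.
\end{lem}

\begin{proof}
Suppose first that $2g+\#S\ge4$. Then $K_X^2(D)$ has degree at least $2g+1$, so it is very ample. Take a general pencil $q_\tau=q_0-\tau q_1$, and let $\varpi=q_0/q_1:X\to\PP^1$. Call a point of $X$ special if it is a critical point of $\varpi$ or lies in $D$. By generality, the critical points are simple and lie outside $D$, and the special points have distinct finite images.

Choose a base point $\tau_0$ and disjoint paths from $\tau_0$ to these images. Each path determines an arc in $X$. For a critical point it is traced by the two zeros of $q_\tau$ that collide. For $s\in D$ it is traced by the zero that runs into $s$. The arcs form a graph $\Gamma$ whose vertices are the branch points of the cover $Y$ defined by $q_{\tau_0}$. The components of $X\setminus\Gamma$ are discs, one for each pole of $\varpi$. In particular $\Gamma$ is connected, and it has at least three vertices.

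Each edge $e$ lifts to a loop $\delta_e\subset Y$. As $Y\setminus\rho^{-1}(\Gamma)$ is a union of discs, the classes $\delta_e$ span the anti-invariant part $H_1(Y,\QQ)^-$. If two edges have exactly one common endpoint, the corresponding loops have intersection number $\pm1$. Any two edges are linked by a sequence of such pairs. The monodromy around the path belonging to $e$ is the Dehn twist along $\delta_e$ or its square.

A subgroup of finite index in the monodromy group contains a power of each twist. A nonzero subspace of $H_1(Y,\QQ)^-$ stable under this subgroup pairs nontrivially with some $\delta_e$. It therefore contains $\delta_e$, and then all the other loops. So the subgroup acts irreducibly. If the Prym variety were non-simple for uncountably many $\tau$, then after a finite base change the family would have a nonzero proper abelian subscheme. This contradicts irreducibility.

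Two cases remain. If $(g,\#S)=(0,3)$, the Prym variety is an elliptic curve. If $(g,\#S)=(1,1)$, let $u:X\to\PP^1$ be a function of degree two with poles at $D$, branched over $c_1,\dots,c_4$, and take $q=(u-\tau)\,dz^2$ with $dz$ holomorphic. The anti-invariant forms on $Y$ are pulled back from the genus two curve $v^2=(u-\tau)\prod_i(u-c_i)$. So the Prym variety is isogenous to the Jacobian of this curve, which is simple for very general $\tau$ by the case $(g,\#S)=(0,4)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prym}]
Take $q$ as in Lemma \ref{simple}, scaled so that $q=(t^{-1}+O(1))\,dt^2$ at $x$. For $j=0,1$ choose a line bundle $\Lambda_j$ of degree $j$ on $X$, and let $A_j$ be the variety of line bundles $\cL$ on $Y$ with $\det\rho_*\cL\cong\Lambda_j$. It is a translate of the Prym variety. Put $A=A_0\sqcup A_1$.

For $\cL\in A$, multiplication by $\lambda$ is a traceless Higgs field $\Phi$ on $E=\rho_*\cL$, with $-\det\Phi=q$. Its residues at $D$ are nonzero and nilpotent, and their kernels define lines $\ell_s$. This gives $\pi:A\to\cZ$, together with a covector $\Phi$ at $\pi(\cL)$. By the spectral correspondence \cite[Proposition 3.6]{BNR}, every traceless pair $(E,\Phi)$ with $\det E\cong\Lambda_j$ and $-\det\Phi=q$ arises in this way. So Lemma \ref{verystable} shows that each $A_j$ dominates a component of $\cZ$. The dimensions agree, and (1) follows.

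The tangent space of $A$ is $H^1(X,(\rho_*\cO_Y)^-)$, and $d\pi$ is induced by the inclusion $(\rho_*\cO_Y)^-\subset\fp$. Let $\theta$ be the invariant form given by Serre duality with $\lambda$. Since $\tr(f\Phi)=\mathrm{Tr}_{Y/X}(f\lambda)$ for functions $f$ on $Y$, we have
\[
\theta=\Phi\circ d\pi .
\]
Let $\xi$ be the invariant vector field given by the class of the principal part of the anti-invariant function $\lambda/dt$ at $x$.

In the frame used in \eqref{v12}, write
\[
\Phi=\begin{pmatrix}\alpha&\beta/t\\ \gamma&-\alpha\end{pmatrix}dt,
\]
with $\alpha,\beta,\gamma$ regular at $x$. Then $q=(\alpha^2+\beta\gamma/t)\,dt^2$, so $\beta(0)\gamma(0)=1$. Moreover
\[
\Phi(v_1)=\Res_x\tr(\Phi v_1)=\beta(0),\qquad \Phi(v_2)=\Res_x\tr(\Phi v_2)=\gamma(0).
\]
The function $\lambda/dt$ acts on $E$ as $\Phi/dt$, which is congruent to $\gamma(0)v_1+\beta(0)v_2$ modulo $\fp$. Therefore
\[
d\pi(\xi)=\gamma(0)v_1+\beta(0)v_2 .
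\]
The lifts $\xi_1$ of $\gamma(0)v_1$ and $\xi_2$ of $\beta(0)v_2$ satisfy \eqref{key}. All these data are defined over a finite extension of $F$.
\end{proof}

\section{Canonical metric on the relative canonical bundles}\label{s-metric}

We fix $A,\pi,\theta,\xi$ and $Z$ as in Proposition \ref{prym}. The field $F$ has only finitely many extensions of a given degree. So we may enlarge $F'$ until every point of $A^\circ$ above $Z(F)$ is $F'$-rational. Put
\[
\tZ=\{a\in A^\circ(F'):\pi(a)\in Z(F)\}.
\]
This is a closed subset of $A^\circ(F')$. It is an $F$-analytic manifold, and $\pi:\tZ\to Z(F)$ is a surjective local isomorphism. We write $p_i$ also for $p_i\circ\pi$.

\subsection{Volume of the fibres}
The restriction of $\theta$ to $T_i$ vanishes nowhere on $A^\circ$. So it defines a metric on the relative canonical bundle of $p_i:\tZ\to M(F)$, that is, a positive density $|\theta|$ on each fibre. For a Borel set $\Omega\subset\tZ$, put
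\[
\mu_i(\Omega)=\sup_{P\in M(F)}\int_{\Omega\cap p_i^{-1}(P)}|\theta| .
\]
The following is a form of Schur's test.

\begin{lem}\label{schur}
For every Borel set $\Omega\subset\tZ$ we have $\|H_{\pi(\Omega)}\|^2\le\mu_1(\Omega)\mu_2(\Omega)$.
\end{lem}

\begin{proof}
By \eqref{key}, the product $\theta|_{T_1}\otimes\theta|_{T_2}$ is the pairing $\la\ ,\ \ra$. Hence on $\tZ$ we may compute the integrand of \eqref{form} with $\kappa_i=\theta|_{T_i}$. For $\varphi,\psi\ge0$, the Cauchy--Schwarz inequality and Fubini's theorem give
\[
(H_{\pi(\Omega)}\varphi,\psi)^2\le\int_\Omega p_1^*\varphi^2\,\big|\theta|_{T_1}\big|\cdot\int_\Omega p_2^*\psi^2\,\big|\theta|_{T_2}\big|
\le\mu_1(\Omega)\mu_2(\Omega)\,\|\varphi\|^2\|\psi\|^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{bounded}
Both $\mu_1(\tZ)$ and $\mu_2(\tZ)$ are finite. In particular, $H_x$ is bounded.
\end{prop}

\begin{proof}
Since $A$ is projective, $A(F')$ is covered by finitely many compact sets, each contained in an affine open subset of $A$. Since $\theta$ is regular, on each of these affine sets it is a finite sum $\sum h_m\,df_m$ with $h_m,f_m$ regular. These functions are bounded on the compact set, so Lemma \ref{uniform} bounds the fibre integrals of $|\theta|$ over it. The last assertion follows from Lemma \ref{schur}.
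\end{proof}

\subsection{Mass near the boundary}

\begin{prop}\label{tail}
For every $\epsilon>0$ there is a compact set $K\subset Z(F)$ with $\|H_{Z(F)\setminus K}\|\le\epsilon$.
\end{prop}

\begin{proof}
Put $W=A\setminus A^\circ$ and let $a\in W(F')$. Choose a connected affine neighbourhood $U$ of $a$, and a nonzero regular function $f$ on $U$ which vanishes on $W\cap U$. Put $f_l=\xi^lf$.

We claim that $f_j(a)\ne0$ for some $j\ge1$. Otherwise, after identifying $\overline F$ with $\CC$, the function $f$ vanishes on the germ of the $\xi$-orbit through $a$. The Zariski closure of this germ is a translate of a nonzero abelian subvariety. By simplicity it is a whole component of $A$, which is absurd.

Fix a compact neighbourhood $K_a\subset U(F')$ of $a$ on which $f_j$ has no zero. For $0<\eta<\min(1,\min_{K_a}|f_j|)$, put
\[
\eta_l=\eta^{2^{j-l}}\quad(0\le l\le j),\qquad\text{so that }\eta_l=\eta_{l+1}^2 .
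\]
Consider a point of $\tZ\cap K_a$ where $|f_0|<\eta_0$. As $|f_j|\ge\eta_j$, there is an $l<j$ with $|f_l|<\eta_l$ and $|f_{l+1}|\ge\eta_{l+1}$. By \eqref{key} we have $f_{l+1}=\xi_1f_l+\xi_2f_l$. So the point lies in one of the sets
\[
\Omega_{l,i}=\big\{\,|f_l|<\eta_l,\ \ |\xi_if_l|\ge\tfrac14\eta_{l+1}\big\}\subset\tZ\cap U(F'),\qquad 0\le l<j,\quad i=1,2 .
\]
Since $\theta(\xi_i)=1$, along the fibres of $p_i$ in $\Omega_{l,i}$ we have
\[
|\theta|=\frac{|df_l|}{|\xi_if_l|}\le\frac{4\,|df_l|}{\eta_{l+1}} .
\]
Lemma \ref{uniform} now gives
\[
\mu_i(\Omega_{l,i})\le C\,\eta_l/\eta_{l+1}\le C\eta ,
\]
with $C$ independent of $\eta$. For the other fibration we use Proposition \ref{bounded}. By Lemma \ref{schur} and subadditivity, the part of $H_x$ supported on $\pi(\tZ\cap K_a\cap\{|f|<\eta_0\})$ has norm at most $C'\eta^{1/2}$.

The compact set $W(F')$ is covered by the interiors of finitely many $K_a$. Taking $\eta$ small for each of them, we obtain an open neighbourhood $\cW$ of $W(F')$ in $A(F')$ with $\|H_{\pi(\tZ\cap\cW)}\|\le\epsilon$. The set $\tZ\setminus\cW$ is compact. Its image $K$ has the required property, because $Z(F)\setminus K\subset\pi(\tZ\cap\cW)$.
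\end{proof}

\section{Compactness of $H_x$}\label{s-compact}

\subsection{Chains of modifications}
Let $C_k$ be the smooth variety of tuples $(z_1,\dots,z_{2k})\in Z^{2k}$ with
\[
p_2(z_1)=p_2(z_2),\quad p_1(z_2)=p_1(z_3),\quad\dots,\quad p_2(z_{2k-1})=p_2(z_{2k}).
\]
The end point maps $e_0=p_1(z_1)$ and $e_1=p_1(z_{2k})$ from $C_k$ to $M$ are smooth. Let $B\subset C_k$ be the closed subset where $(e_0,e_1):C_k\to M\times M$ is not smooth.

\begin{lem}\label{chain}
For some $k$, and after shrinking $Z$, the set $B$ is nowhere dense in every fibre of $e_0$.
\end{lem}

\begin{proof}
Let $\mathcal C_k$ be defined in the same way with $\cZ$ in place of $Z$. It parametrizes sequences of $2k$ elementary modifications and is a tower of $\PP^1$-bundles over $\Bun$. So it is irreducible over each component of $\Bun$, and it contains $C_k$ as a dense open subset.

Two geometric points in the same component of $\Bun$ are represented by bundles with isomorphic determinants. These bundles are isomorphic over the affine curve $X\setminus\{x\}$, and the isomorphism can be corrected by elementary matrices so that it matches the lines at $S$. The two points then differ only by a choice of lattice at $x$. Up to homothety, any two lattices are joined by elementary modifications. The number of steps is even, since each step changes the component.

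Thus, for each component $M_j$ of $M$, the images of the $\mathcal C_k$ cut out an increasing sequence of constructible sets which covers $M_j\times M_j$. As $\overline F$ is uncountable, these sets are dense for large $k$. For such $k$, generic smoothness shows that $B$ is nowhere dense in $C_k$. It is then nowhere dense in the fibres of $e_0$ over a dense open set $M^\circ\subset M$. Replace $Z$ by $Z\cap p_1^{-1}(M^\circ)$.
\end{proof}

\begin{prop}\label{local}
If $Z$ is as in Lemma \ref{chain}, then $H_K$ is a compact operator for every compact set $K\subset Z(F)$.
\end{prop}

\begin{proof}
Use a smooth positive density on $M(F)$ to identify half-densities with functions. By Fubini's theorem,
\[
\big((H_K^*H_K)^k\varphi,\psi\big)=\int_{K_k}(\varphi\circ e_0)\,(\overline\psi\circ e_1)\,dm .
\]
Here $m$ is a smooth positive density on $C_k(F)$, and $K_k=C_k(F)\cap K^{2k}$ is compact. For a Borel set $\Omega\subset K_k$, let $R_\Omega$ be the operator obtained by integrating only over $\Omega$. Let $m_{i,P}$ be the measure induced by $m$ on the fibre $e_i^{-1}(P)$. As in Lemma \ref{schur},
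\[
\|R_\Omega\|^2\le\sup_Pm_{0,P}(\Omega)\cdot\sup_Pm_{1,P}(K_k),
\]
and the second factor is finite.

Let $\Omega_n$ be compact neighbourhoods of $B(F)\cap K_k$ in $K_k$ which decrease to this set. The functions $P\mapsto m_{0,P}(\Omega_n)$ are upper semicontinuous and supported in a fixed compact set. By Lemma \ref{chain} they decrease to zero. By Dini's theorem the convergence is uniform, so $\|R_{\Omega_n}\|\to0$.

The set $K_k\setminus\Omega_n$ is relatively compact in the locus where $(e_0,e_1)$ is a submersion. Hence $R_{K_k\setminus\Omega_n}$ has a bounded kernel with compact support, and is Hilbert--Schmidt. It follows that $(H_K^*H_K)^k$ is compact. Since $H_K^*H_K$ is self-adjoint, it is compact too, and therefore so is $H_K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Choose $Z$ small enough for both Proposition \ref{prym} and Lemma \ref{chain}. By Proposition \ref{bounded}, $H_x$ is bounded. As explained in Section \ref{s-hecke}, this gives the assertions on convergence, self-adjointness and commutativity. By Proposition \ref{tail}, $H_x$ is a norm limit of operators $H_K$ with $K$ compact, and these are compact by Proposition \ref{local}. \qed

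\section{Discreteness of the spectrum}\label{s-kernel}

In this section $F=\CC$. On $\fsl_2(\CC)$, let $db$ be a translation invariant holomorphic volume form, and put $w=-\det b$. For $\Psi\in C_c^\infty(\fsl_2(\CC))$ and $u\ne0$, consider the orbital integral
\[
I_\Psi(u)=\int_{\{w=u^2\}}\Psi\,|db/dw| .
\]
We recall the following case of Harish-Chandra's limit formula.

\begin{thm}[\cite{HC}]\label{HC}
The function $I_\Psi$ extends smoothly to $u=0$, and $\partial_u\partial_{\bar u}I_\Psi(0)=c_0\Psi(0)$ for a constant $c_0\ne0$.
\end{thm}

Indeed, up to a constant factor,
\[
I_\Psi(u)=\int_{\mathrm{SU}(2)}\int_\CC\Psi\Big(k\begin{pmatrix}u&n\\0&-u\end{pmatrix}k^{-1}\Big)\,|dn|\,dk .
\]
If $\Psi$ vanishes near $0$, then $I_\Psi$ is a smooth function of $u^2$. So the distribution $\Psi\mapsto\partial_u\partial_{\bar u}I_\Psi(0)$ is supported at $0$. It is invariant under dilations, hence a multiple of the Dirac mass, and it is nonzero on $e^{-\tr bb^*}$.

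\subsection{Proof of Theorem \ref{kernel}}
We may assume that $U$ is a disc with coordinate $t$. We use $dt$ to normalize $H_u$ for every point $u\in U$. Let $\psi\in\cH$ be killed by all these operators.

\smallskip
\emph{Step 1: a uniform bound.}
For nonnegative continuous $\varphi,\varphi'$ with compact support, the function $u\mapsto(H_u\varphi,\varphi')$ is lower semicontinuous by Fatou's lemma. Hence so is $u\mapsto\|H_u\|$, which is finite by Theorem \ref{main}. By Baire's theorem it is bounded on a smaller disc. We replace $U$ by this disc and centre $t$ in it.

\smallskip
\emph{Step 2: colliding two points.}
Let $\cY$ be the space of pairs consisting of a point $E$ of $M$ and a subsheaf $E''\subset E$ of colength two, such that $\det E''\to\det E$ has divisor $\{t^2=w\}$ for some $w$ near $0$. Let $r_1:\cY\to M$ and $r_2:\cY\to\Bun$ be given by $E$ and $E''$. The map $(r_1,w)$ is proper. Let $\Sigma\subset\cY$ be the locus where $E''=tE$ over $U$. On $\Sigma$ we have $w=0$ and $r_1=r_2$.

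Near a point of $\Sigma$ we can write $E=(t-b)^{-1}E''$ in a local frame of $E''$, with $b\in\fsl_2(\CC)$ small and $w=-\det b$. The pair $(r_2,b)$ is a system of local coordinates on $\cY$. In particular $\Sigma$ has codimension three.

Away from $\Sigma$, a suitable frame $s_1,s_2$ of $E$ has $E''=\cO s_1\oplus\cO(t^2-w)s_2$. There both $(r_1,w)$ and $(r_2,w)$ are smooth of relative dimension two. As in \eqref{v12}, their relative tangent spaces are $\cO/(t^2-w)$ and $(t^2-w)^{-1}\cO/\cO$, placed in opposite corners of a matrix. The sum of the residues of $\tr(vv')\,dt$ pairs them perfectly, also when $w=0$. Together with $dw$, this gives an isomorphism
\[
r_1^*K_M\otimes r_2^*K_{\Bun}\cong K_{\cY}^2
\]
on $\cY\setminus\Sigma$. It extends across $\Sigma$ by Hartogs' theorem.

A smooth half-density $\varphi$ on $M$ therefore defines a smooth section $\sigma_\varphi$ of $r_2^*|K_{\Bun}|^{1/2}\otimes|K_{\cY/\Bun}|$, where the relative canonical bundle is that of $r_2$. For any section $\sigma$ of this bundle and $w\neq0$, put
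\[
J_\sigma(w)=\int_{\cY_w}\sigma\cdot r_2^*\overline\psi\,/\,|dw| .
\]
For $w=u^2\ne0$, the fibre $\cY_w$ parametrizes pairs of modifications at $u$ and $-u$. So for $\varphi$ with compact support,
\begin{equation}\label{zero}
J_{\sigma_\varphi}(u^2)=(H_uH_{-u}\varphi,\psi)=(H_{-u}\varphi,H_u\psi)=0 .
\end{equation}

\smallskip
\emph{Step 3: the contribution away from $\Sigma$.}
Let $\sigma$ be smooth with compact support in $\cY\setminus\Sigma$. We claim that, for an arbitrary $\psi\in\cH$, the function $J_\sigma$ extends smoothly to $w=0$.

The section $\sigma$ is bounded in absolute value by $\sigma_{\varphi_0}$ for some smooth $\varphi_0\ge0$ with compact support. So Step 1 shows that $J_\sigma$ is bounded by $C_\sigma\|\psi\|$ for $w\ne0$. Suppose for the moment that $\psi$ is smooth with compact support in $M$. Then $J_\sigma$ is smooth. Since $(r_2,w)$ is smooth off $\Sigma$, a constant real vector field $\partial$ on the $w$-disc lifts to a smooth vector field $V$ on $\cY\setminus\Sigma$ tangent to the fibres of $r_2$. The Lie derivative $L_V\sigma$ is a section of the same kind as $\sigma$, and
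\[
\partial J_\sigma=J_{L_V\sigma}.
\]
Thus every derivative of $J_\sigma$ is bounded by a constant times $\|\psi\|$. The claim follows by approximating $\psi$ in $\cH$.

\smallskip
\emph{Step 4: the contribution of $\Sigma$.}
Let $\varphi$ be smooth and supported in a small ball in $M$. For $w$ near $0$, write $\sigma_\varphi=\sigma_0+\sigma_1$, where $\sigma_0$ has compact support in a chart $(r_2,b)$ and $\sigma_1$ has compact support in $\cY\setminus\Sigma$. Integrating first over the variable $r_2$, we get $J_{\sigma_0}(u^2)=I_\Psi(u)$, where
\[
\Psi\in C_c^\infty(\fsl_2(\CC)),\qquad\Psi(0)=\int_Mc\,\varphi\,\overline\psi .
\]
Here $c$ is a smooth positive function on the ball which does not depend on $\varphi$. By \eqref{zero},
\[
I_\Psi(u)+J_{\sigma_1}(u^2)=0 .
\]
Apply $\partial_u\partial_{\bar u}$ at $u=0$. The second term contributes nothing, by Step 3 and the chain rule. So Theorem \ref{HC} gives $\Psi(0)=0$. Since $\varphi$ is arbitrary, $\psi=0$.

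The last assertion of the theorem now follows from the spectral theorem for a commuting family of compact self-adjoint operators. \qed

\subsection{Remarks on groups of higher rank}
For a general group and coweight, the two fibrations have some relative dimension $d$, and their relative tangent bundles are still paired by a residue. The proof of boundedness would carry over if one had holomorphic $d$-forms $\Theta_1,\Theta_2$, on a projective variety generically finite over the Hecke correspondence, such that $\Theta_1|_{T_1}\otimes\Theta_2|_{T_2}$ is the determinant of this pairing. For $d=1$ the pairing is a single Hitchin Hamiltonian, which is why $\theta$ works. We do not know how to construct such forms when $d>1$.

\section{Appendix I: A uniform integrability lemma}\label{s-app}

We keep the notation of Section \ref{s-metric}. The following elementary estimate is loosely analogous to the uniform convergence lemma of \cite{LWX}.

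\begin{lem}\label{uniform}
Let $f$ be a regular function on an affine open set $U\subset A$. There is a constant $C$ such that, for $i=1,2$, every $P\in M(F)$ and every $r>0$,
\[
\int_{p_i^{-1}(P)\,\cap\,\tZ\,\cap\,U(F')\,\cap\,\{|f|\le r\}}|df|\le Cr .
\]
\end{lem}

\begin{proof}
Let $R$ denote Weil restriction from $F'$ to $F$, and put
\[
V=R(U\cap A^\circ)\times_{R(Z_{F'})}Z .
\]
This $F$-variety is \'etale over $Z$, and $V(F)=\tZ\cap U(F')$. The coordinates $f^{(1)},\dots,f^{(n)}$ of $f$ in a basis of $F'$ over $F$ are regular functions on $V$. On $V(F)$ we have
\[
|f^{(l)}|\le C_1|f|,\qquad |df|\le C_1\sum_l|df^{(l)}| ,
\]
where the differentials are taken along the fibres of $p_i$.

Consider the morphism $(p_i,f^{(l)}):V\to M\times\mathbb A^1$. It is \'etale exactly where $df^{(l)}$ is nonzero on the fibre of $p_i$. The fibres of an \'etale morphism of varieties have bounded cardinality, say at most $N$. By the change of variables formula, the integral of $|df^{(l)}|$ over the set in the statement is at most $N$ times the volume of $\{u\in F:|u|\le C_1r\}$. This bound is $O(r)$ and does not depend on $P$.
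\end{proof}

\begin{thebibliography}{EFK3}

\bibitem[BNR]{BNR} A. Beauville, M. S. Narasimhan and S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. \textbf{398} (1989), 169--179.

\bibitem[BK06]{BK06} A. Braverman and D. Kazhdan, \emph{Some examples of Hecke algebras for two-dimensional local fields}, Nagoya Math. J. \textbf{184} (2006), 57--84.

\bibitem[BK22]{BK22} A. Braverman and D. Kazhdan, \emph{Automorphic functions on moduli spaces of bundles on curves over local fields: a survey}, Proceedings of the ICM 2022, arXiv:2112.08139.

\bibitem[EFK1]{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, Proc. Sympos. Pure Math. \textbf{103.2} (2021), arXiv:1908.09677.

\bibitem[EFK2]{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. \textbf{172} (2023), 2015--2071.

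\bibitem[EFK3]{EFK3} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Analytic Langlands correspondence for $PGL_2$ on $\PP^1$ with parabolic structures over local fields}, Geom. Funct. Anal. \textbf{32} (2022), 725--831.

\bibitem[HC]{HC} Harish-Chandra, \emph{Fourier transforms on a semisimple Lie algebra I, II}, Amer. J. Math. \textbf{79} (1957), 193--257 and 653--686.

\bibitem[Hit]{Hit} N. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. \textbf{54} (1987), 91--114.

\bibitem[Kly]{Kly} D. Klyuev, \emph{Analytic Langlands correspondence for $\PGL_2(\CC)$ on a genus one curve with parabolic structures}, preprint, 2023.

\bibitem[Kon]{Kon} M. Kontsevich, \emph{Notes on motives in finite characteristic}, in: Algebra, Arithmetic, and Geometry, Vol. II, Progr. Math. \textbf{270}, Birkh\"auser, 2009, 213--247.

\bibitem[Lau]{Lau} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. \textbf{57} (1988), 647--671.

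\bibitem[LWX]{LWX} C. Li, X. Wang and C. Xu, \emph{Quasi-projectivity of the moduli space of smooth K\"ahler--Einstein Fano manifolds}, arXiv:1502.06532.

\bibitem[Tes]{Tes} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, in: Geometry and Physics, Vol. I, Oxford Univ. Press, 2018.

\end{thebibliography}

\end{document}
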